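\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\DT}{\mathrm{DT}_{\mathrm{depth}}}
\newcommand{\Adv}{\mathrm{Adv}}
\newcommand{\Q}{\mathrm{Q}}
\newcommand{\E}{\mathop{\mathbb{E}}}

\begin{document}

\title{Adversary weights and switching lemmas for quantum query algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a switching lemma for total functions that has the optimal, linear dependence on quantum query complexity, and we show that Fourier concentration alone does not imply a switching lemma. Our results are as follows.
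\begin{enumerate}
\item Let $f$ be a total function on $\{0,1\}^n$ with positive-weight adversary bound $\Adv(f)$. After a random $p$-restriction, $f$ requires decision tree depth at least $d$ with probability at most $(24\,p\,\Adv(f))^d$. If $f$ has a bounded-error quantum algorithm with $T$ queries, the probability is therefore $(O(pT))^d$. The earlier bounds were $(O(pT^2))^d$ and $(O(pT))^{\Omega(d^{1/3})}$.
\item There are boolean functions on $n$ variables with degree-criticality at most $24$ and criticality $\Omega(n^{1/3}/\log^2 n)$. This gives a negative answer to Rossman's question of whether the two measures agree up to a constant factor.
\end{enumerate}
\end{abstract}

\tableofcontents

\section{Introduction}

A function that is easy to compute tends to become trivial once most of its variables are fixed. Switching lemmas quantify this effect. A \emph{random $p$-restriction} $\rho$ leaves each variable free independently with probability $p$, and sets the others to uniformly random bits. Following Rossman \cite{Ros19}, a function $f$ is called \emph{$\lambda$-critical}, for $\lambda\geq1$, if
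\begin{equation}\label{eq:crit}
\Pr_\rho[\DT(f|_\rho)\geq d]\leq(p\lambda)^d
\end{equation}
for all $p\in[0,1]$ and all integers $d\geq1$, where $\DT$ denotes decision tree depth. The least such $\lambda$ is the \emph{criticality} of $f$. Replacing $\DT$ in \eqref{eq:crit} by the degree over the reals gives the weaker notion of \emph{degree-criticality}.

The method goes back to Furst, Saxe and Sipser \cite{FSS84} and Ajtai \cite{Ajt83}. H\aa stad's switching lemma \cite{Has86} says that a DNF of width $t$ is $5t$-critical. Sharp bounds are also known for constant depth circuits and formulas \cite{Has14,Ros19,HMS23}. Gopalan, Servedio, Tal and Wigderson \cite{GSTW16} proved a switching lemma in which sensitivity takes the place of width.

For a function computed by a quantum algorithm with $T$ queries, there are two lines of work. Aaronson, Ingram and Kretschmer \cite{AIK22} and Agarwal and Ben-David \cite{AB24} proved restriction lemmas whose parameters depend on the number of variables. Wang \cite{Wan26} recently removed this dependence and obtained the bound $(O(pT^2))^d$, which holds even for partial functions and bounded polynomials. This bound has the right decay in $d$, but it says nothing unless $p=O(1/T^2)$. For total functions the sensitivity lemma gives the same threshold, since sensitivity can be of order $T^2$.

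The second line is Fourier analytic. The argument of Tal \cite{Tal14} shows that a total boolean function with a $T$-query algorithm is $O(T)$-degree-critical. This has the right threshold $p\approx1/T$. However, passing from degree to depth by the inequality $\DT=O(\deg^3)$ \cite{Mid04} leaves only a tail of $(O(pT))^{\Omega(d^{1/3})}$. Rossman \cite{Ros19} asked whether this loss can always be avoided: does degree-criticality $\lambda$ imply criticality $O(\lambda)$?

\subsubsection*{Our results}

We obtain the right threshold and the right decay together. The bound holds for the positive-weight adversary bound $\Adv(f)$ (Definition \ref{def:adv}), which is at most a constant times the bounded-error quantum query complexity $\Q(f)$. It also does not need the free variables to be chosen independently. Call a random restriction \emph{$p$-bounded} if every set $U$ of variables is entirely free with probability at most $p^{|U|}$, and the remaining variables receive uniformly random values.

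\begin{thm}\label{thm:upper}
Let $f:\{0,1\}^n\to\Sigma$ be a function into a finite set, and let $\rho$ be a $p$-bounded restriction. For every integer $d\geq1$,
\[
\Pr_\rho[\DT(f|_\rho)\geq d]\leq\big(24\,p\,\Adv(f)\big)^d.
\]
In particular, every nonconstant total function $f$ is $O(\Q(f))$-critical.
\end{thm}

The linear dependence is optimal. The parity of $K$ bits has $\Adv\leq K$ and $\Q\leq K$, and for $p\leq1/K$ it remains nonconstant under a random $p$-restriction with probability at least $pK/2$.

Our second result is that the answer to Rossman's question is no, by a polynomial margin. So the quantum case of Theorem \ref{thm:upper} is not a consequence of degree-criticality alone.

\begin{thm}\label{thm:lower}
For all sufficiently large $n$, there is a boolean function on $n$ variables that is $24$-degree-critical and has criticality $\Omega(n^{1/3}/\log^2n)$.
\end{thm}

We outline the proof of Theorem \ref{thm:upper}. The adversary bound assigns to each input $x$ weights $w(x,i)$ on the variables, of total at most $K=\Adv(f)$. Its guarantee concerns pairs: if $f(x)\neq f(y)$, then $\sqrt{w(x,i)w(y,i)}$ sums to at least $1$ over the variables where $x$ and $y$ differ. As in the encoding proof of Razborov \cite{Raz95} and the sampling proof in \cite{Wan26}, one can try to locate the free variables by sampling from the weights at a single input. That input may put a total weight of only $1/K$ on them, and this is where a second factor of $K$ is lost.

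We instead work with two opposite corners of a subcube. By a recurrence, we extend $w$ from variables to sets of variables, so that at every input the sets of size $r$ have total weight at most $(12K)^r$. We then show that if a boolean $f$ has full degree on the subcube spanned by a set $S$, the weights of $S$ at any two opposite corners have product at least $1$. When $f$ differs at the two corners, the adversary guarantee lets us remove one variable. When it agrees, the product rule applied to $f^2=f$ splits the subcube into two smaller subcubes of full degree. Finally, we build a decision tree by repeatedly querying monomials of maximum degree, as in the algorithms of Nisan and Smolensky (see \cite{BdW02}) and Midrijanis \cite{Mid04}. Such a monomial survives every setting of the other variables, so the weights of successive rounds multiply. Maximal sensitive trees play a similar role in \cite{GSTW16}.

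\subsubsection*{Implications for formulas and circuits}

The same proof gives a multi-switching lemma in the sense of \cite{Has14}. For functions $f_1,\dots,f_M$ and a restriction $\rho$, let $\mathrm{CD}_\ell(\rho)$ be the least depth of a decision tree on the free variables such that, at each of its leaves, every $f_j$ has decision tree depth less than $\ell$.

\begin{thm}\label{thm:multi}
Let $f_1,\dots,f_M$ be total functions on $\{0,1\}^n$ with $\Adv(f_j)\leq K$, and let $\ell\geq1$ be an integer with $2^\ell\geq M$. For every $p$-bounded restriction $\rho$ and every integer $d\geq1$,
\[
\Pr_\rho[\mathrm{CD}_\ell(\rho)\geq d]\leq(96\,pK)^d.
\]
\end{thm}

\begin{cor}\label{cor:apps}
Let $K\geq1$.
\begin{enumerate}
\item A boolean function $f$ on $n$ variables with $\Adv(f)\leq K$ has a decision tree of size $O(2^{n-n/(48K)})$.
\item A De Morgan formula with $L$ leaves is $24\sqrt L$-critical.
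\item Fix $\Delta\geq1$ and let $s\geq2$. Let $H$ be an AND/OR/NOT circuit of unbounded fan-in and depth $\Delta$, with at most $s$ gates and $M\leq s$ inputs. If $f_1,\dots,f_M$ are boolean functions with $\Adv(f_j)\leq K$, then $H(f_1,\dots,f_M)$ has criticality $K\cdot O(\log s)^\Delta$.
\end{enumerate}
\end{cor}

Rossman raised part (2) as a special case of his question. Thus this case holds although the general implication fails.

Section \ref{sec:upper} proves Theorems \ref{thm:upper} and \ref{thm:multi}. It ends by identifying what the proof uses beyond Fourier concentration. This suggests the functions of Section \ref{sec:guard}, with which we prove Theorem \ref{thm:lower} in Section \ref{sec:lower}. Corollary \ref{cor:apps} is derived in Appendix \ref{app:cor}.

\section{Preliminaries}

\subsection{Decision trees and random restrictions}

All functions are total. A function is \emph{boolean} if its values lie in $\{0,1\}$, and its degree is that of the real multilinear polynomial representing it. For $x\in\{0,1\}^n$ and $S\subseteq[n]$, we write $x^S$ for $x$ with the coordinates in $S$ flipped. We abbreviate $x^{\{i\}}$ to $x^i$, and $S\setminus\{i\}$ to $S-i$.

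\begin{defn}
\emph{(Subcubes and faces)} A subcube is a set $C(x,\Lambda)=\{x^T:T\subseteq\Lambda\}$. We write $\Lambda(C)=\Lambda$ for its set of free variables. For $S\subseteq\Lambda(C)$, the \emph{$S$-faces} of $C$ are the $2^{|S|}$ subcubes obtained from $C$ by fixing the variables in $S$.
\end{defn}

We identify a restriction with its subcube. We write $\DT(f|_C)$ for the least depth of a deterministic decision tree that computes $f$ on $C$.

\begin{defn}
\emph{($p$-bounded restrictions)} Let $\Lambda\subseteq[n]$ be a random set with $\Pr[U\subseteq\Lambda]\leq p^{|U|}$ for all $U\subseteq[n]$, and let $x\in\{0,1\}^n$ be uniform and independent of $\Lambda$. Then $\rho=C(x,\Lambda)$ is a $p$-bounded restriction.
\end{defn}

The terminology follows \cite{PRST16}. A random $p$-restriction is $p$-bounded. Conditioned on $\rho$, the point $x$ is uniform in $\rho$.

\subsection{The adversary bound}

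We use the adversary bound of Ambainis \cite{Amb02} in the minimax form of \cite{LM08,SS06}.

\begin{defn}\label{def:adv}
\emph{(Weight schemes)} A weight scheme of cost $K$ for $f:\{0,1\}^n\to\Sigma$ is a function $w:\{0,1\}^n\times[n]\to\mathbb{R}_{\geq0}$ such that
\begin{align}
\sum_{i\in[n]}w(x,i)&\leq K &&\text{for every }x,\label{eq:cost}\\
\sum_{i:\,x_i\neq y_i}\sqrt{w(x,i)\,w(y,i)}&\geq1 &&\text{whenever }f(x)\neq f(y).\label{eq:pair}
\end{align}
The least cost of a weight scheme for $f$ is denoted by $\Adv(f)$.
\end{defn}

The following is the only fact about quantum algorithms that we need.

\begin{thm}[\cite{LM08,SS06}]\label{thm:advQ}
For every $f:\{0,1\}^n\to\Sigma$, we have $\Adv(f)=O(\Q(f))$, with a universal implied constant.
\end{thm}

\subsection{Basic identities for derivatives}

For $g:\{0,1\}^n\to\mathbb{R}$ and $S\subseteq[n]$, define
\[
\partial_Sg(x)=\sum_{T\subseteq S}(-1)^{|S\setminus T|}g(x^T).
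\]
In particular, $\partial_\emptyset g=g$.

\begin{lem}\label{lem:basic}
The following hold for all $g,h:\{0,1\}^n\to\mathbb{R}$.
\begin{enumerate}
\item If $i\in S$, then $\partial_Sg(x)=\partial_{S-i}g(x^i)-\partial_{S-i}g(x)$.
\item $\partial_S(gh)(x)=\sum_{T\subseteq S}\partial_Tg(x)\,\partial_{S\setminus T}h(x^T)$.
\item Suppose that $g$ is nonconstant on a subcube $C$, and let $S$ be the set of variables of a monomial of maximum degree in $g|_C$. Then $\partial_Sg(x)\neq0$ for every $x\in C$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), separate the terms with $i\in T$ from the others. For (2), the right side expands to
\[
\sum_{A\subseteq T\subseteq B\subseteq S}(-1)^{|T\setminus A|+|S\setminus B|}\,g(x^A)\,h(x^B).
\]
For fixed $A$ and $B$, the sum over $T$ vanishes unless $A=B$. The remaining terms add up to $\partial_S(gh)(x)$.

For (3), part (1) shows that $\partial_S$ annihilates every monomial that misses a variable of $S$. By maximality, the only other term of $g|_C$ is $c\prod_{i\in S}x_i$, with $c\neq0$. This term is nonzero at exactly one of the points $x^T$ with $T\subseteq S$, so $\partial_Sg(x)=\pm c$.
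\end{proof}

\section{Upper bound}\label{sec:upper}

Theorem \ref{thm:upper} is trivial for constant functions. So fix a nonconstant $f:\{0,1\}^n\to\Sigma$ and a weight scheme $w$ for it, of cost $K>0$.

\subsection{Recurrence for $\omega$}

\begin{defn}
\emph{(Set weights)} A set weight is a function $\beta(x,S)\geq0$ of a point $x\in\{0,1\}^n$ and a set $S\subseteq[n]$. For $z>0$, its \emph{mass} at $z$ is
\[
\|\beta\|_z=\max_x\sum_{S\neq\emptyset}\beta(x,S)\,z^{|S|}.
\]
A set $S\subseteq\Lambda(C)$ is \emph{$\beta$-heavy on $C$} if
\[
2^{-|S|}\sum_{T\subseteq S}\beta(x^T,S)\geq1\qquad\text{for every }x\in C.
\]
\end{defn}

We want a set weight of small mass for which every subcube on which $f$ is nonconstant has a nonempty heavy set. Put $\omega(x,\emptyset)=1$, and for $S\neq\emptyset$ define
\begin{equation}\label{eq:rec}
\omega(x,S)=\sum_{i\in S}w(x,i)\Big(\omega(x,S-i)+\omega(x^i,S-i)\Big)+\sum_{\emptyset\neq T\subsetneq S}\omega(x,T)\,\omega(x^T,S\setminus T).
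\end{equation}
All sets on the right are smaller than $S$, so $\omega$ is well defined and nonnegative.

\subsection{Upper bound on $\omega$}

\begin{lem}\label{lem:mass}
$\|\omega\|_{1/(12K)}\leq\frac13$.
\end{lem}

\begin{proof}
Let $z=1/(12K)$ and
\[
A_r=\max_x\sum_{1\leq|S|\leq r}\omega(x,S)\,z^{|S|},
\]
so that $A_0=0$. Fix $x$ and $r\geq1$. Multiply \eqref{eq:rec} by $z^{|S|}$ and sum over $1\leq|S|\leq r$.

A term of the first sum is determined by $i$ and the set $S'=S-i$, which has size at most $r-1$ and may be empty. By \eqref{eq:cost}, these terms contribute at most
\[
z\sum_{i\in[n]}w(x,i)\sum_{|S'|\leq r-1}\Big(\omega(x,S')+\omega(x^i,S')\Big)z^{|S'|}\leq2Kz\,(1+A_{r-1}).
\]
A term of the second sum is determined by the nonempty sets $T$ and $T'=S\setminus T$. These terms contribute at most
\[
\sum_{1\leq|T|\leq r-1}\omega(x,T)z^{|T|}\sum_{1\leq|T'|\leq r-1}\omega(x^T,T')z^{|T'|}\leq A_{r-1}^2.
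\]
Hence $A_r\leq\frac16(1+A_{r-1})+A_{r-1}^2$. If $A_{r-1}\leq\frac13$, then $A_r\leq\frac29+\frac19=\frac13$, and the lemma follows by induction.
\end{proof}

\subsection{Lower bound on $\omega$}

The next lemma is the main step of the proof.

\begin{lem}\label{lem:corners}
Let $\sigma\in\Sigma$, and let $g:\{0,1\}^n\to\{0,1\}$ be the indicator of $f^{-1}(\sigma)$. If $\partial_Sg(x)\neq0$, then
\[
\omega(x,S)\,\omega(x^S,S)\geq1.
\]
\end{lem}

\begin{proof}
We use induction on $|S|$, for all $x$ simultaneously. For $S=\emptyset$ both factors equal $1$. Let $S\neq\emptyset$ and $y=x^S$.

\medskip\noindent\textbf{Case $g(x)\neq g(y)$:} Then $f(x)\neq f(y)$, so \eqref{eq:pair} applies. For $i\in S$, put
\[
a_i=\omega(x,S-i)+\omega(x^i,S-i),\qquad b_i=\omega(y,S-i)+\omega(y^i,S-i).
\]
By Lemma \ref{lem:basic}(1), there is $v\in\{x,x^i\}$ with $\partial_{S-i}g(v)\neq0$. The point $v^{S-i}$ is $y^i$ or $y$, so the induction hypothesis gives
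\[
a_ib_i\geq\omega(v,S-i)\,\omega(v^{S-i},S-i)\geq1.
\]
Keep only the first sum in \eqref{eq:rec}, and apply the Cauchy--Schwarz inequality and then \eqref{eq:pair}:
\[
\omega(x,S)\,\omega(y,S)\geq\Big(\sum_{i\in S}w(x,i)a_i\Big)\Big(\sum_{i\in S}w(y,i)b_i\Big)\geq\Big(\sum_{i\in S}\sqrt{w(x,i)w(y,i)}\Big)^2\geq1.
\]

\noindent\textbf{Case $g(x)=g(y)$:} Apply Lemma \ref{lem:basic}(2) to the identity $g=g\cdot g$. The terms $T=\emptyset$ and $T=S$ are $g(x)\,\partial_Sg(x)$ and $\partial_Sg(x)\,g(y)$. Moving them to the left gives
\[
\big(1-2g(x)\big)\,\partial_Sg(x)=\sum_{\emptyset\neq T\subsetneq S}\partial_Tg(x)\,\partial_{S\setminus T}g(x^T).
\]
The left side is nonzero, because $1-2g(x)=\pm1$. Hence $S$ has a partition into nonempty sets $T$ and $T'$ such that, with $u=x^T=y^{T'}$,
\[
\partial_Tg(x)\neq0\qquad\text{and}\qquad\partial_{T'}g(u)\neq0.
\]
By the induction hypothesis,
\[
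\omega(x,T)\,\omega(u,T)\geq1\qquad\text{and}\qquad\omega(u,T')\,\omega(y,T')\geq1.
\]
The second sum in \eqref{eq:rec} gives
\[
\omega(x,S)\geq\omega(x,T)\,\omega(u,T')\qquad\text{and}\qquad\omega(y,S)\geq\omega(y,T')\,\omega(u,T).
\]
Multiplying these two inequalities finishes the proof.
\end{proof}

\begin{lem}\label{lem:heavy}
If $f$ is nonconstant on a subcube $C$, then some nonempty set is $\omega$-heavy on $C$.
\end{lem}

\begin{proof}
Let $\sigma$ be a value taken by $f$ on $C$. The indicator $g$ of $f^{-1}(\sigma)$ is nonconstant on $C$. Let $S\neq\emptyset$ be the set of variables of a monomial of maximum degree in $g|_C$. By Lemmas \ref{lem:basic}(3) and \ref{lem:corners}, every $v\in C$ satisfies
\[
\frac{\omega(v,S)+\omega(v^S,S)}{2}\geq\sqrt{\omega(v,S)\,\omega(v^S,S)}\geq1.
\]
For $x\in C$, averaging this over the points $v=x^T$ with $T\subseteq S$ shows that $S$ is heavy.
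\end{proof}

\subsection{From heavy sets to decision trees}

We now chain heavy sets along a long branch of a decision tree. Since the argument is used twice, we state it for a general notion of depth.

\begin{defn}
\emph{(Depth measures)} A depth measure assigns an integer $\mu(C)\geq0$ to each subcube $C$, such that for every $S\subseteq\Lambda(C)$, some $S$-face $C'$ of $C$ has $\mu(C')\geq\mu(C)-|S|$.
\end{defn}

Both $C\mapsto\DT(f|_C)$ and $C\mapsto\mathrm{CD}_\ell(C)$ are depth measures, because a tree may query all of $S$ and then proceed optimally on each face.

\begin{lem}\label{lem:chain}
Let $\mu$ be a depth measure, let $z>0$, and let $\beta$ be a set weight with $\|\beta\|_{2z}\leq1$. Suppose that every subcube $C$ with $\mu(C)\geq1$ has a nonempty $\beta$-heavy set. Then for every integer $d$ there is a set weight $\beta_d$ such that:
\begin{enumerate}
\item $\beta_d(x,U)=0$ whenever $|U|<d$;
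\item $\sum_{U\subseteq[n]}\beta_d(x,U)\,z^{|U|}\leq1$ for every $x$;
\item every subcube $C$ with $\mu(C)\geq d$ has a $\beta_d$-heavy set.
\end{enumerate}
Moreover, $\Pr_\rho[\mu(\rho)\geq d]\leq(p/z)^d$ for every $p$-bounded restriction $\rho$ and every $d\geq1$.
\end{lem}

\begin{proof}
For $d\leq0$, let $\beta_d(x,U)$ be $1$ if $U=\emptyset$ and $0$ otherwise. All three properties hold, with the empty set as the heavy set. For $d\geq1$, define
\begin{equation}\label{eq:chain}
\beta_d(x,U)=\sum_{\emptyset\neq S\subseteq U}\beta(x,S)\sum_{T\subseteq S}\beta_{d-|S|}(x^T,U\setminus S).
\end{equation}
We verify the properties by induction on $d$.

If $|U|<d$, then $|U\setminus S|<d-|S|$ in every term, which gives (1). For (2), the induction hypothesis at the points $x^T$ gives
\[
\sum_U\beta_d(x,U)z^{|U|}\leq\sum_{S\neq\emptyset}\beta(x,S)z^{|S|}\sum_{T\subseteq S}\sum_{U'}\beta_{d-|S|}(x^T,U')z^{|U'|}\leq\sum_{S\neq\emptyset}\beta(x,S)(2z)^{|S|}\leq1.
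\]

For (3), let $\mu(C)\geq d$. Choose a nonempty set $S$ that is $\beta$-heavy on $C$, and an $S$-face $C'$ with $\mu(C')\geq d-|S|$. By induction, some $U'\subseteq\Lambda(C)\setminus S$ is $\beta_{d-|S|}$-heavy on $C'$. We claim that $U=S\cup U'$ is $\beta_d$-heavy on $C$.

Fix $x\in C$, and let $x'$ be the point of $C'$ that agrees with $x$ outside $S$. For $R\subseteq S$ and $R'\subseteq U'$, the points $x^{R\cup R'}$ and $(x')^{R'}$ differ only inside $S$. So a single term of \eqref{eq:chain} gives
\[
\beta_d(x^{R\cup R'},U)\geq\beta\big((x^{R'})^R,S\big)\,\beta_{d-|S|}\big((x')^{R'},U'\big).
\]
The second factor does not depend on $R$. For each fixed $R'$, the first factor has average at least $1$ over $R$, since $x^{R'}\in C$ and $S$ is heavy on $C$. The second factor has average at least $1$ over $R'$, since $x'\in C'$ and $U'$ is heavy on $C'$. This proves the claim.

It remains to bound the probability, and we may assume $p\leq z$. If $U$ is $\beta_d$-heavy on $C$, then $\beta_d(x,U)$ has average at least $1$ over $x\in C$. By (3), every subcube $C$ therefore satisfies
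\[
\mathbf{1}[\mu(C)\geq d]\leq\E_{x\in C}\ \sum_{U\subseteq\Lambda(C)}\beta_d(x,U).
\]
Take the expectation over $\rho=C(x,\Lambda)$. Using the independence of $x$ and $\Lambda$, and then (1) and (2), we get
\[
\Pr_\rho[\mu(\rho)\geq d]\leq\E_x\sum_U\beta_d(x,U)\Pr[U\subseteq\Lambda]\leq\E_x\sum_{|U|\geq d}\beta_d(x,U)\,z^{|U|}\Big(\frac pz\Big)^{|U|}\leq\Big(\frac pz\Big)^d.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Take $K=\Adv(f)$. Apply Lemma \ref{lem:chain} with $\mu(C)=\DT(f|_C)$, $\beta=\omega$ and $z=1/(24K)$. Its hypotheses hold by Lemmas \ref{lem:mass} and \ref{lem:heavy}, and it gives the bound $(24pK)^d$. The statement about $\Q(f)$ follows from Theorem \ref{thm:advQ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:multi}]
Constant functions can be discarded, so assume that each $f_j$ is nonconstant and $K>0$. Apply Lemma \ref{lem:chain} to each $f_j$ as in the previous proof, using a weight scheme of cost $K$. Let $\beta^{(j)}_\ell$ be the set weight that it produces for $d=\ell$, and put $\beta=\sum_{j=1}^M\beta^{(j)}_\ell$. Properties (1) and (2) give
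\[
\|\beta\|_{1/(48K)}\leq2^{-\ell}\sum_{j=1}^M\big\|\beta^{(j)}_\ell\big\|_{1/(24K)}\leq M2^{-\ell}\leq1.
\]
If $\mathrm{CD}_\ell(C)\geq1$, then $\DT(f_j|_C)\geq\ell$ for some $j$. By property (3), some set is $\beta^{(j)}_\ell$-heavy on $C$. This set is also $\beta$-heavy, and it is nonempty by property (1). A second application of Lemma \ref{lem:chain}, with $\mu=\mathrm{CD}_\ell$ and $z=1/(96K)$, proves the theorem.
\end{proof}

\subsection{Observations from the proof}\label{sub:obs}

\begin{rem}
Condition \eqref{eq:pair} is needed for pairs that are not neighbours. Let $n=2^m-1\geq7$, and let $f$ be the indicator of the Hamming code. At a codeword, give every variable weight $1/\sqrt n$. At any other point, give weight $\sqrt n$ to the one variable whose flip leads to a codeword. These weights have cost $\sqrt n$ and satisfy \eqref{eq:pair} for all neighbouring pairs. However, for $p=2\ln(2n)/n$, the free columns of the parity check matrix span $\mathbb{F}_2^m$ with probability at least $1-n(1-p)^{(n+1)/2}\geq\frac12$. In that event $f|_\rho$ is nonconstant, so the criticality of $f$ is $\Omega(n/\log n)$.
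\end{rem}

\begin{rem}
Lemmas \ref{lem:corners} and \ref{lem:heavy} use that $f$ is total. We therefore do not improve the lemma of \cite{Wan26} for partial functions or for arbitrary bounded polynomials. We also leave open whether $\Adv(f)$ can be replaced by the approximate degree in Theorem \ref{thm:upper}.
\end{rem}

For a boolean $f$, there is a simpler set weight satisfying Lemma \ref{lem:heavy}, namely $\beta(x,S)=(\partial_Sf(x))^2$. Fourier concentration bounds $\sum_S\beta(x,S)z^{|S|}$ on average over $x$. The induction in Lemma \ref{lem:chain}, however, needs a bound at \emph{every} $x$, and this is what Lemma \ref{lem:mass} supplies.

To separate criticality from degree-criticality, we should thus hide a hard function in a small part of the cube, where it has little effect on averages. A part of measure $2^{-D}$ hides a function of degree $D$. An event of probability $2^{-D}$ is still significant in \eqref{eq:crit} when $d=D$. So we need a function of degree $D$ that keeps decision tree depth $D$ under a random $p$-restriction with $p$ small.

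\section{Guarded functions}\label{sec:guard}

We start from a function whose depth is much larger than its degree. Replacing each variable by a parity uses up this gap and makes the function survive restrictions. A conjunction of new variables then confines it to a small subcube.

\begin{defn}\label{def:guard}
\emph{(Guarded function)} Let $h:\{0,1\}^N\to\{0,1\}$, and let $D\geq k\geq1$ be integers with $\deg(h)\leq k$ and $\DT(h)\geq D$. Put $m=\lfloor D/k\rfloor$. The guarded function of $h$ is the function on $Nm+D$ variables given by
\[
G(x,y)=y_1y_2\cdots y_D\cdot h\Big(\bigoplus_{j=1}^mx_{1,j},\ \dots,\ \bigoplus_{j=1}^mx_{N,j}\Big).
\]
We call $y_1,\dots,y_D$ the \emph{guards}, and $x_{i,1},\dots,x_{i,m}$ the $i$'th \emph{block}.
\end{defn}

Each parity has degree $m$, and $G$ vanishes unless all guards equal $1$. Hence
\begin{equation}\label{eq:props}
\deg(G)\leq D+km\leq2D\qquad\text{and}\qquad\E[G^2]\leq2^{-D}.
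\end{equation}

For $h$ we use the pointer function of G\"o\"os, Pitassi and Watson, with its input symbols encoded in binary.

\begin{thm}[\cite{GPW18}]\label{thm:gpw}
For every integer $t\geq2$, there is a boolean function $h_t$ on $O(t^2\log t)$ variables that has an unambiguous DNF of width $O(t\log t)$ and satisfies $\DT(h_t)\geq t^2$.
\end{thm}

In an unambiguous DNF, each input satisfies at most one term. The function is then the sum of its terms, so $\deg(h_t)=O(t\log t)$.

\section{Lower bound}\label{sec:lower}

In this section, $G$ is as in Definition \ref{def:guard}, and $\rho$ is a random $p$-restriction.

\subsection{The degree after a restriction}

We use the relation between Fourier moments and restricted degree from \cite{Tal14,GSTW16}, and include its short proof.

\begin{lem}\label{lem:degcrit}
$G$ is $24$-degree-critical.
\end{lem}

\begin{proof}
We may assume $p\leq1/24$. Write $G=\sum_R\hat G_R\chi_R$, where $\chi_R(v)=(-1)^{\sum_{i\in R}v_i}$. We have $\partial_S\chi_R=(-2)^{|S|}\chi_R$ if $S\subseteq R$, and $\partial_S\chi_R=0$ otherwise. By Parseval's identity and \eqref{eq:props}, for every $j\geq1$,
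\[
\sum_{|S|=j}\E_v\big[(\partial_SG(v))^2\big]=4^j\sum_R\binom{|R|}{j}\hat G_R^2\leq4^j\binom{2D}{j}2^{-D}\leq12^j.
\]
The last step uses $\binom{2D}{j}3^{-j}\leq(4/3)^{2D}\leq2^D$.

Let $\rho=C(v,\Lambda)$. If $\deg(G|_\rho)=j$, then by Lemma \ref{lem:basic}(3), the integer $\partial_SG(v)$ is nonzero for some $S\subseteq\Lambda$ of size $j$. Hence
\[
\Pr_\rho[\deg(G|_\rho)=j]\leq\sum_{|S|=j}\Pr[S\subseteq\Lambda]\,\E_v\big[(\partial_SG(v))^2\big]\leq(12p)^j.
\]
Summing over $j\geq d$ gives at most $2(12p)^d\leq(24p)^d$.
\end{proof}

\subsection{The depth after a restriction}

\begin{lem}\label{lem:critlow}
If $G$ is $\lambda$-critical, then $\lambda\geq\dfrac{m}{4\ln(2N)}$.
\end{lem}

\begin{proof}
Let $p=\ln(2N)/m$. If $p>1$, the claim follows from $\lambda\geq1$. Otherwise, consider the event that every block contains a free variable and no guard is fixed to $0$. The first condition has probability at least $1-Ne^{-pm}=\frac12$. The second is independent of the first and has probability $\big(\frac{1+p}{2}\big)^D\geq2^{-D}$.

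When the event occurs, set the free guards to $1$, and fix all but one free variable in each block. What remains of $G|_\rho$ is $h$ with some of its inputs negated. So $\DT(G|_\rho)\geq D$, and
\[
(p\lambda)^D\geq\Pr_\rho[\DT(G|_\rho)\geq D]\geq2^{-D-1}\geq4^{-D}.
\]
Thus $\lambda\geq1/(4p)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $t$ be large. Take $h=h_t$ from Theorem \ref{thm:gpw}, $D=t^2$ and $k=\lceil ct\log t\rceil$, where the constant $c$ is chosen so that $\deg(h_t)\leq k$. Then $m=\Theta(t/\log t)$, and $G$ has $Nm+D=O(t^3)$ variables. By Lemmas \ref{lem:degcrit} and \ref{lem:critlow}, $G$ is $24$-degree-critical and has criticality $\Omega(t/\log^2t)$.

Given $n$, choose $t=\Theta(n^{1/3})$ so that $G$ has at most $n$ variables. Adding dummy variables changes neither measure.
\end{proof}

\begin{rem}
Any polynomial gap between degree and depth, on polynomially many variables, gives a polynomial separation. For example, the iterated not-all-equal function of \cite{NS94} has $N=D=3^j$ and $k=2^j$, and it already yields criticality $\Omega(n^{0.26})$.
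\end{rem}

\appendix

\section{Proof of Corollary \ref{cor:apps}}\label{app:cor}

We use two facts stated in \cite{Ros19}. A $\lambda$-critical boolean function on $n$ variables has a decision tree of size $O(2^{(1-1/(2\lambda))n})$. A circuit of depth $\Delta+1$ and size $s$ has criticality $O(\log s)^\Delta$.

\medskip\noindent\textbf{Part (1).} Combine the first fact with Theorem \ref{thm:upper}, taking $\lambda=24K$.

\medskip\noindent\textbf{Part (2).} By Theorem \ref{thm:upper}, it suffices to show $\Adv(f)\leq\sqrt L$. This inequality is due to Laplante, Lee and Szegedy \cite{LLS06}, and we recall a proof. A literal has a weight scheme of cost $1$, and a function has the same weight schemes as its negation. So it is enough to consider $f=f_1\vee f_2$, where $f_b$ has a scheme $w_b$ of cost $K_b>0$, and to construct a scheme of cost $K=\sqrt{K_1^2+K_2^2}$.

If $f(x)=0$, put $w(x,i)=\big(K_1w_1(x,i)+K_2w_2(x,i)\big)/K$. If $f(y)=1$, choose $b$ with $f_b(y)=1$ and put $w(y,i)=(K/K_b)\,w_b(y,i)$. In both cases the total weight is at most $K$. For such a pair $x,y$ we have $f_b(x)\neq f_b(y)$ and $w(x,i)w(y,i)\geq w_b(x,i)w_b(y,i)$, so \eqref{eq:pair} holds.

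\medskip\noindent\textbf{Part (3).} Let $F=H(f_1,\dots,f_M)$, $\ell=\lceil\log_2s\rceil$ and $p_1=1/(768K)$. Apply a random $p_1$-restriction $\rho_1$, and put $e=\mathrm{CD}_\ell(\rho_1)$. Theorem \ref{thm:multi} gives $\Pr[e\geq j]\leq8^{-j}$, so $\E[4^e]\leq\sum_{j\geq0}2^{-j}=2$.

Fix $\rho_1$ and a tree of depth $e$ as in the definition of $\mathrm{CD}_\ell$. At each leaf, every $f_j$ and its negation have DNFs and CNFs with at most $s$ terms or clauses. Push the negations of $H$ to its inputs, and substitute CNFs into AND gates and DNFs into OR gates. This shows that at each leaf, $F$ has a circuit of depth at most $\Delta+1$ with $O(s^2)$ gates. By the second fact, it is $\lambda$-critical there for some $\lambda=O(\log s)^\Delta$ that does not depend on $\rho_1$ or the leaf.

Now apply a random $p_2$-restriction $\rho_2$, where $p_2\lambda\leq1$. Suppose that $F$ still requires depth at least $d$. Then for some leaf and some $j$, exactly $j$ variables on the path to that leaf remain free, and the function at the leaf requires depth at least $d-j$. These two events concern disjoint sets of variables. The second has probability at most $(p_2\lambda)^{d-j}$, which holds trivially when $j\geq d$. A union bound over the at most $2^e$ leaves gives probability at most
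\[
2^e\sum_{j=0}^e\binom ej\,p_2^j\,(p_2\lambda)^{d-j}\leq4^e(p_2\lambda)^d.
\]
The composition of $\rho_1$ and $\rho_2$ is a random $p$-restriction $\rho$ with $p=p_1p_2$. Averaging over $\rho_1$, we get
\[
\Pr_\rho[\DT(F|_\rho)\geq d]\leq2(p_2\lambda)^d\leq(1536\,K\lambda\,p)^d
\]
for all $p\leq p_1/\lambda$. For larger $p$, the right side exceeds $1$. \qed

\end{document}
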